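\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}

\numberwithin{equation}{section}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\eps}{{\varepsilon}}

\DeclareMathOperator{\diam}{{diam}}
\DeclareMathOperator{\vol}{{vol}}
\DeclareMathOperator{\rank}{{rank}}

\begin{document}

\title[The diameter of a cobordism class]
{Cobordism classes of bounded signature have bounded diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
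By a theorem of Gromov, a lower bound on sectional curvature and an upper bound on diameter bound the signature of a closed connected manifold. This paper proves the converse: oriented cobordism classes of bounded signature can be represented by connected manifolds with curvature at least $-1$ and uniformly bounded diameter. We also find the sharp rate at which the diameter must grow with the signature. The proof combines a twisting operation on circle actions with a random network of hyperbolic manifolds.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\Omega_n$ be the oriented cobordism group. The {\it diameter} $d(\alpha)$ of a class $\alpha\in\Omega_n$ is the infimum of $\diam(M,g)$ over all closed connected oriented Riemannian manifolds $(M,g)$ which represent $\alpha$ and have sectional curvature $K_g\ge -1$. To understand the function $d$ is to understand which cobordism classes are compatible with a lower curvature bound and an upper diameter bound. The group $\Omega_n$ is finite unless $n$ is divisible by four, and the signature $\sigma$ is an isomorphism on $\Omega_4$. So we assume throughout that $n=4k\ge 8$.

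Under a two-sided curvature bound the situation is simple. Chern-Weil theory and volume comparison bound every Pontryagin number in terms of the diameter, and only finitely many classes occur. Under a lower curvature bound alone, the finiteness theorem of Grove, Petersen and Wu \cite{GPW} gives the same conclusion as long as the volume stays away from zero. When collapse is allowed, there is still Gromov's Betti number theorem \cite{Gr}, which shows that $|\sigma(\alpha)|$ is at most exponential in $d(\alpha)$.

It is natural to ask whether there are further restrictions. Lott \cite{Lott} studied this for the $\widehat A$-genus of spin manifolds. In the oriented case, Dessai and Tuschmann \cite{DT} found nonnegatively curved manifolds in infinitely many classes of $\Omega_n$. Kotschick \cite{Ko} showed that a rational linear combination of Pontryagin numbers which is bounded on connected nonnegatively curved manifolds must be a multiple of the signature, and Herrmann and Weisskopf \cite{HW} investigated the spin analogue. These results rest on particular families of examples. They exclude further linear restrictions on oriented classes, but they do not exclude nonlinear or torsion restrictions, and they give no bound on the diameter of an arbitrary class.

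We show that there are no further restrictions of any kind.

\begin{theorem}\label{main_theorem}
A subset of $\Omega_n$ can be represented by closed connected manifolds with sectional curvature at least $-1$ and uniformly bounded diameter if and only if the signature is bounded on it.
\end{theorem}

This is the qualitative part of a sharp estimate. Write $\|\alpha\|$ for the largest absolute value of a Pontryagin number of $\alpha$.

\begin{theorem}\label{sharp_theorem}
For every $\eps>0$ there is a constant $C=C(n,\eps)$ with the following properties.
\begin{enumerate}
\item Every $\alpha\in\Omega_n$ satisfies
$$
\frac{1}{n-1}\log(1+|\sigma(\alpha)|)-C\;\le\; d(\alpha)\;\le\;\frac{1+\eps}{n-2}\log(1+|\sigma(\alpha)|)+C .
$$
\item For each integer $s$, all but finitely many of the classes $\alpha$ with $\sigma(\alpha)=s$ satisfy
$$
d(\alpha)\;\ge\;\frac{1}{n-2}\log(1+|s|)-C .
$$
\item Every $\alpha\in\Omega_n$ satisfies
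$$
d(\alpha)\;\le\;\frac{1+\eps}{n-1}\log(1+\|\alpha\|)+C .
$$
\end{enumerate}
\end{theorem}

There are infinitely many classes of each signature $s$, and $s[\CP^{2k}]$ is one of them. Hence both coefficients in (i) are optimal: as $|s|\to\infty$,
$$
\inf_{\sigma(\alpha)=s}d(\alpha)\sim\frac{\log|s|}{n-1},
\qquad
\sup_{\sigma(\alpha)=s}d(\alpha)\sim\frac{\log|s|}{n-2}.
$$
The two rates differ because very large Pontryagin numbers force collapse, and collapse costs one dimension of volume growth.

Our manifolds are not claimed to have nonnegative curvature, so the theorems above do not imply those of \cite{DT} and \cite{Ko}. Nor does our method settle the following.

\vskip 2mm

\noindent {\bf Problem} (a). Is $d(\alpha)=0$ for every class $\alpha$ of signature zero? (b). Is the elliptic genus bounded on connected spin $n$-manifolds with curvature at least $-1$ and diameter at most $D$?

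\vskip 2mm

Two consequences of Theorem \ref{sharp_theorem} are immediate. The first follows from (i) and (iii). For the second, note that a polynomial which is bounded on a coset of $\ker\sigma$ is constant there.

\begin{corollary}
The diameters $d(t\alpha)$, $t=1,2,\dots$, are bounded if $\sigma(\alpha)=0$, and are asymptotic to $(\log t)/(n-1)$ otherwise. A polynomial in the Pontryagin numbers which is bounded on $\{\alpha\mid d(\alpha)\le D\}$ for every $D$ is a polynomial in the signature.
\end{corollary}

\section{The signature controls the diameter of a cobordism class}\label{setup}

There are two cheap ways to change the cobordism class of a manifold while keeping a lower curvature bound. The first is to insert a fixed piece of topology into a large flat region. This changes the class by a bounded amount, and we will see that $N$ such regions fit into a manifold whose diameter is of order $\log N$. The second is to twist along the orbits of a circle action. This can change the class by an arbitrarily large amount at no cost in diameter. We use twisting to reach a subgroup of finite index in $\ker\sigma$, and insertion for the rest. The two operations are compatible as long as the insertions are made equivariantly.

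\begin{definition}
A {\em circle manifold} is a closed connected oriented manifold with a smooth $S^1$-action having a free orbit. Let $h:S^3\to S^2$ be the Hopf map. If $M$ is a circle manifold and $f:M\to S^2$ is a smooth invariant map, the {\em twist} of $M$ by $f$ is
$$
M_f=\{(x,y)\in M\times S^3\mid f(x)=h(y)\}/S^1,
$$
where $S^1$ acts diagonally, and hence freely.
\end{definition}

A nontrivial circle action on a connected manifold has a free orbit once we divide by its kernel. The twist is a special case of a construction studied by Swann \cite{Sw}. On a region where $f$ has the constant value $h(y_0)$, the map $x\mapsto[x,y_0]$ identifies $M$ with $M_f$.

The next lemma uses the familiar device of shrinking the fibers of a principal bundle and passing to a quotient (cf.\ \cite{Ch}, \cite{FY}).

\begin{lemma}\label{twist}
Let $g$ be an invariant metric on a circle manifold $M$ with $K_g\ge-\kappa$, where $\kappa\ge0$. For every smooth invariant $f:M\to S^2$ and every $\delta>0$, the connected manifold $M_f$ has a metric with curvature at least $-\kappa-\delta$ and diameter at most $\diam(M,g)+\delta$.
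\end{lemma}

\begin{proof}
Let $P=\{(x,y)\mid f(x)=h(y)\}$. The projection $\pi:P\to M$ is a principal circle bundle, and the Hopf connection pulls back to a connection form $\theta$ on it. The metrics $g_r=\pi^*g+r^2\theta^2$ are invariant under the diagonal action, and their diameters tend to $\diam(M,g)$ as $r\to0$.

Cover $M$ by finitely many closed disks $U$ over which $P$ is trivial. Over $U$ we have $\theta=d\varphi+A$ for a one-form $A$ on $U$. With $u=r\varphi$, the metric $g_r$ is locally $g+(du+rA)^2$. This converges in $C^2$, uniformly on $U\times\R$, to the product metric. So $K_{g_r}\ge-\kappa-\delta$ for small $r$. The Riemannian submersion $P\to M_f$ does not increase the diameter, and by O'Neill's formula it preserves the lower curvature bound.
\end{proof}

For a circle manifold $F$, let $E(F)=(F\times S^3)/S^1$. This is a bundle over $S^2$ with fiber $F$. Let $\psi:S^2\to S^2$ have degree $t$, and let $f$ be the composite of $\psi$ with the projection $S^2\times F\to S^2$. Then $(S^2\times F)_f$ is the pullback $\psi^*E(F)$. The map $\psi$ is bordant over $S^2$ to $t$ times the identity, and pulling $E(F)$ back over a bordism gives
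\begin{equation}\label{linear}
[(S^2\times F)_f]=t\,[E(F)].
\end{equation}

We need two facts from cobordism theory. Both are in essence classical; compare \cite{Co} for bundles over $S^2$ and \cite{GL} for a similar use of Wall's generators.

\begin{lemma}\label{generators}
\begin{enumerate}
\item There are circle manifolds $F_1,\dots,F_p$ of dimension $n-2$ such that the classes $[E(F_i)]$ generate a subgroup of finite index in $\ker(\sigma:\Omega_n\to\Z)$.
\item Every element of $\Omega_n$ is a sum of classes of circle manifolds.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A bundle over $S^2$ has signature zero by \cite{CHS}. Let $S^1$ act on $\CP^2$ by multiplication on the first homogeneous coordinate. For $j\ge2$ let
$$
V_j=(\CP^2\times S^{4j-5})/S^1,
$$
with the circle action inherited from $\CP^2$. Put $a=2j-2$. Then $E(V_j)$ is the projective bundle $P(\lambda\oplus\C^2)$ over $B=S^2\times\CP^{a-1}$, where $e=c_1(\lambda)$ is the sum of generators of $H^2$ of the two factors. In particular $e^a[B]=\pm a$.

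The stable Chern roots of the tangent bundle along the fibers are $x+e,x,x$, where $x^2(x+e)=0$. Integration along the fiber takes $x^{i+2}$ to $(-e)^i$, and so it takes $(x+e)^{a+2}$ to
$$
\sum_{l=2}^{a+2}(-1)^l\binom{a+2}{l}e^a=(a+1)e^a .
$$
The tangent bundle of $B$ contributes nothing to the power sum of degree $a+2$ in the Chern roots, for dimensional reasons. As $a$ is even, the Milnor number of $E(V_j)$ is
$$
\big((x+e)^{a+2}+2x^{a+2}\big)[E(V_j)]=\pm a(a+3)\ne0 .
$$
By Thom's theorem (see \cite{St}), $\Omega_*\otimes\Q$ is therefore the polynomial ring on $[\CP^2]$ and the $[E(V_j)]$. Since $\sigma(\CP^2)=1$, the kernel of $\sigma$ in $\Omega_n\otimes\Q$ is spanned by the monomials other than $[\CP^2]^k$. Each of these has the form $[E(V_j)\times Y]=[E(V_j\times Y)]$ with $Y$ connected. Since $\Omega_n$ is finitely generated, (i) follows.

(ii) Modulo torsion, the ring $\Omega_*$ is generated by the complex projective spaces and the Milnor hypersurfaces $\{\sum_{l\le i}x_ly_l=0\}\subset\CP^i\times\CP^j$, $1\le i\le j$ (see \cite{St}). The circle acts nontrivially on the former, and on the latter by $(x_0,y_0)\mapsto(zx_0,z^{-1}y_0)$. Hence it acts nontrivially on their products, with either orientation.

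For $a$ odd and $b\ge2$ even, let $P(a,b)$ be the Dold manifold, the quotient of $S^a\times\CP^b$ by the involution $(x,w)\mapsto(-x,\overline w)$. Reflection in the last coordinate of $S^a$ induces an involution of $P(a,b)$; let $Q(a,b)\to S^1$ be its mapping torus. Let $X$ be a product of complex projective spaces, manifolds $P(a,b)$, and at least one manifold $Q(a,b)$. Adding the projections gives a fiber bundle $X\to S^1$ whose fiber is connected, orientable and dual to $w_1(X)$. By Wall's determination of $\Omega_*$ \cite{Wa}, the classes of these fibers generate the torsion subgroup. Real rotations of the first two coordinates of $\CP^b$ commute with both involutions. So $SO(2)$ acts on $Q(a,b)$, preserving each fiber of $Q(a,b)\to S^1$ and acting nontrivially on it. This gives a nontrivial action on the fiber of $X\to S^1$.
\end{proof}

Next we build manifolds of small diameter with many flat regions. That random gluing gives nearly optimal diameter is known for graphs \cite{BC} and for hyperbolic surfaces \cite{BCP}. Since we only need a lower curvature bound, a rather soft version of this idea works in every dimension.

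\begin{lemma}\label{network}
Let $m\ge2$ and $\eps>0$, and let $\rho$ be sufficiently large. There is a constant $C=C(m,\eps,\rho)$ such that for every $N\ge1$ there is a closed connected oriented Riemannian $m$-manifold $Z$ with the following properties.
\begin{enumerate}
\item $Z$ is an oriented boundary and has curvature at least $-1-\eps$.
\item $Z$ contains a family of at least $N$ disjoint closed Euclidean balls of radius $\rho$, and is flat near them.
\item The complement $Z^\circ$ of the interiors of these balls has intrinsic diameter at most $\frac{1+\eps}{m-1}\log N+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat large $N$, and to prove (iii) with $3\eps$ in place of $\eps$.

{\em Step 1: necks and cells.} Fix a metric on $S^{m-1}\times[0,1]$ which near each end is isometric to a neighborhood of the boundary in the Euclidean unit ball. Scaled by a large factor $\rho$, it has curvature at least $-1$. We call the result a {\em neck}. A neck can be substituted for two Euclidean balls of radius $\rho$, and composing with a reflection if necessary we can do this compatibly with given orientations.

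Consider on $\R^m$ the metric
$$
\frac{dr^2}{1+\chi(r)r^2}+r^2g_{S^{m-1}} .
$$
Its sectional curvatures lie between $-\chi$ and $-\chi-r\chi'/2$. It is Euclidean where $\chi\equiv0$ and hyperbolic where $\chi\equiv1$. Choose a smooth nondecreasing $\chi$ with $r\chi'\le2\eps$ which equals $0$ for $r\le10\rho$ and equals $1$ for large $r$. This is possible because $\int dr/r$ diverges. We obtain a number $r_0$ and a Riemannian ball, the {\em cell}, which has curvature at least $-1-\eps$ and can be substituted for a hyperbolic ball of radius $r_0$. In the Euclidean part of the cell mark five disjoint balls of radius $\rho$. One of them will belong to the family in (ii), and the other four are available for necks.

{\em Step 2: blocks.} Choose $\Delta>2r_0$ with $\pi\sinh r_0\le\eps(\Delta-2r_0)$. In the rest of this proof $c$ denotes constants depending only on $m,\eps,\rho$. Let $R\ge\Delta+1$ be a large number, to be fixed in Step 4 independently of $N$. Closed hyperbolic $m$-manifolds exist \cite{Bo} and have residually finite fundamental groups, so there is a closed connected oriented hyperbolic $m$-manifold $Y$ with injectivity radius greater than $R$. Choose a maximal $\Delta$-separated subset of $Y$, call its points {\em sites}, and let $\nu$ be their number.

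The balls of radius $\Delta$ about the sites cover $Y$. Those whose centers are within distance $R$ of a given site cover the ball of radius $R-\Delta$ about it. Comparing volumes, every site has at least $\mu$ sites within distance $R$, where
\begin{equation}\label{growth}
\log\mu\ge(m-1)R-c .
\end{equation}
We take $R$ so large that $\mu\ge8$.

A geodesic of length at most $R$ meets at most $1+R/(\Delta-2r_0)$ of the balls of radius $r_0$ about the sites. It can be led around each of them along an arc of length at most $\pi\sinh r_0$. Hence, if two sites are within distance $R$, the spheres of radius $r_0$ about them are joined outside all these open balls by a path of length at most
\begin{equation}\label{detour}
(1+\eps)R+c .
\end{equation}

{\em Step 3: random wiring.} Take a disjoint union of copies of $Y\sqcup-Y$ whose set $S$ of sites has cardinality $q$ with $N\le q\le N+2\nu$. Call this union a {\em layer}. For $A\subset S$ let $A^+$ be the set of sites which lie within distance $R$ of a site of $A$ in the same component. Put
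$$
b=\lceil(\log q)^2\rceil,\qquad L=1+\left\lceil\frac{\log q}{\log(\mu/4)}\right\rceil .
$$
As $N$ is large, $b\le q/4$. Partition $S$ into {\em groups} of size between $b$ and $2b$.

Given permutations $\pi_1,\dots,\pi_L$ of $S$ and a group $B$, let $A_0(B)=B$ and $A_l(B)=(\pi_lA_{l-1}(B))^+$. We claim that the permutations can be chosen so that
\begin{equation}\label{meet}
\pi_LA_{L-1}(B)\cap B'\ne\emptyset\quad\text{for all groups }B,B' .
\end{equation}

Choose them uniformly and independently. Let $A\subset S$ be a fixed set of size $a$ and let $\pi$ be a uniform permutation. A given site lies outside $(\pi A)^+$ with probability at most $(1-a/q)^\mu\le e^{-\mu a/q}$. So the expected size of $(\pi A)^+$ is at least $\frac12\min(\mu a,q)$. Exchanging one element of $\pi A$ for another changes this size by at most $\nu$. Revealing the images of the elements of $A$ one at a time therefore gives a martingale with $a$ steps and differences bounded by $\nu$. Since $\min(\mu a,q)\ge a$, Azuma's inequality shows that
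$$
|(\pi A)^+|\ge\tfrac14\min(\mu a,q)
$$
except with probability at most $\exp(-a/32\nu^2)$.

Apply this successively to $A_0(B),\dots,A_{L-2}(B)$. As long as no exception occurs, the sizes stay at least $b$, and $|A_{L-1}(B)|\ge q/4$ by the choice of $L$. In that case $\pi_LA_{L-1}(B)$ misses a given group with probability at most $(3/4)^b$. So \eqref{meet} fails with probability at most
$$
qL\exp(-b/32\nu^2)+q^2(3/4)^b ,
$$
which is less than $1$ for large $N$. This proves the claim.

{\em Step 4: assembly.} Take $L+1$ layers, numbered $0,\dots,L$, and form a graph on their sites. Join the site $x$ of layer $l-1$ to the site $\pi_lx$ of layer $l$. In layers $0$ and $L$, also join the sites of each group by a binary tree of diameter at most $2\log_2(2b)$. Every site lies on at most four edges. Substitute a cell for the ball of radius $r_0$ about each site, and for each edge join the two cells by a neck, respecting orientations. This defines $Z$. It is obtained from equally many copies of $Y$ and $-Y$ by oriented surgeries on $0$-spheres, so (i) holds, and (ii) is clear.

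All paths below lie in $Z^\circ$. Every point of $Z^\circ$ is within distance $c$ of the boundary of a cell, and moving within a cell or across an edge costs at most $c$. Let $x$ and $x'$ be any two sites. At most $L$ edges lead from $x$ to a group $B$ in layer $0$, and at most $L$ edges lead from $x'$ to a group $B'$ in layer $L$. By \eqref{meet}, some site of $B$ is joined to some site of $B'$ by $L$ edges and $L-1$ paths as in \eqref{detour}. Using the trees inside $B$ and $B'$, we get
$$
\diam Z^\circ\le L\big((1+\eps)R+c\big)+c\log(2b)+c .
$$
The constants $c$ here and in \eqref{growth} do not depend on $R$. So we may fix $R$ so large that
$$
\frac{(1+\eps)R+c}{\log(\mu/4)}\le\frac{1+2\eps}{m-1}.
$$
Since $\log b=o(\log N)$, this gives (iii).
\end{proof}

For the lower bounds we need Gromov's theorem in a form which records the dependence on the size of the manifold. It follows from two results of \cite{Gr}; see also \cite{Ab}. Homology has rational coefficients.

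\vskip 2mm

\noindent (a) There are constants $r_n\in(0,1]$ and $c_n$ such that in a closed $n$-manifold with curvature at least $-1$, the map $H_*(B(x,r))\to H_*(B(x,5r))$ has rank at most $c_n$ for all $x$ and all $r\le r_n$.

\vskip 2mm

\noindent (b) Let $U_i^j$, for $i$ in a finite set $I$ and $0\le j\le n+1$, be open sets in a manifold, with the closure of $U_i^j$ contained in $U_i^{j+1}$. Put $U_J^j=\bigcap_{i\in J}U_i^j$. Then for $p\le n$ the map $H_p(\bigcup_iU_i^0)\to H_p(\bigcup_iU_i^{n+1})$ has rank at most
$$
\sum_{j=0}^n\ \sum_{\emptyset\ne J\subset I}\rank\big(H_*(U_J^j)\to H_*(U_J^{j+1})\big).
$$

\begin{lemma}\label{betti}
If a closed connected oriented $n$-manifold $M$ with curvature at least $-1$ is covered by $N$ balls of radius $1$, then $1+|\sigma(M)|\le C(n)N$.
\end{lemma}

\begin{proof}
Let $r=10^{-n-1}r_n$, let $\{x_i\}_{i\in I}$ be a maximal $r$-separated set, and put $U_i^j=B(x_i,10^jr)$. The sets $U_i^0$ cover $M$. By the Bishop-Gromov inequality, a ball of radius $1$ contains at most $c(n)$ of the points $x_i$. So $|I|\le c(n)N$, and for each $j\le n$ at most $2^{c(n)}|I|$ of the sets $U_J^j$ are nonempty. If $U_J^j$ is nonempty and $i\in J$, then
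$$
U_J^j\subset B(x_i,10^jr)\subset B(x_i,5\cdot10^jr)\subset U_J^{j+1}.
$$
By (a) and (b), the total Betti number of $M$ is at most $C(n)N$. It is at least $1+|\sigma(M)|$.
\end{proof}

Theorem \ref{main_theorem} follows from part (i) of Theorem \ref{sharp_theorem}, which we can now prove.

\begin{proof}[Proof of Theorem \ref{sharp_theorem}]
{\em The upper bound in} (i). Let $F_1,\dots,F_p$ be as in Lemma \ref{generators}(i). Choose representatives for the finitely many cosets in $\ker\sigma$ of the subgroup generated by the $[E(F_i)]$. By Lemma \ref{generators}(ii), write each representative as a sum of classes of circle manifolds. Let $\mathcal X$ be the finite collection consisting of these circle manifolds, the manifolds $\pm\CP^{2k}$ with an effective circle action, and the manifolds $S^2\times F_i$.

For $X\in\mathcal X$, let $X^\circ$ be the complement of an open invariant tube around a free orbit. When $X=S^2\times F_i$, choose the closed tube inside $U\times F_i$, where $U\subset S^2$ is a small open disk. Give $X^\circ$ an invariant metric such that a neighborhood of its boundary is equivariantly isometric, preserving orientation, to a neighborhood of the boundary in the flat product $S^1\times D^{n-1}$. Here $S^1$ has length $1$ and $D^{n-1}$ has radius $1$. Scale all these metrics by one large factor $\rho$, so that they have curvature at least $-1$. These choices depend only on $n$.

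Let $\alpha\in\Omega_n$ have signature $s$. Then
$$
\alpha=s[\CP^{2k}]+\beta+\sum_{i=1}^pt_i[E(F_i)]
$$
for a coset representative $\beta$ and integers $t_i$. Make a list of members of $\mathcal X$: take $|s|$ copies of $\CP^{2k}$, oriented according to the sign of $s$, the summands of $\beta$, and one copy of each $S^2\times F_i$. The list has length $N\le|s|+C(n)$.

Apply Lemma \ref{network} with $m=n-1$. Give $S^1\times Z$ the product metric, with $S^1$ of length $\rho$, and let the circle rotate the first factor. For each $X$ on the list, substitute $X^\circ$ for the product of $S^1$ with one of the Euclidean balls. We obtain a circle manifold $M$ with an invariant metric of curvature at least $-1-\eps$. Every point of $M$ is within a distance $C(n)$ of $S^1\times Z^\circ$. Hence
\begin{equation}\label{diamM}
\diam M\le\frac{1+\eps}{n-2}\log(1+|s|)+C(n,\eps).
\end{equation}
Note that $M$ does not depend on the integers $t_i$.

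Choose smooth maps $\psi_i:S^2\to S^2$ of degree $t_i$ which send $U$ to a base point $*$. Define $f:M\to S^2$ to be $\psi_i$ composed with the projection on $(S^2\times F_i)^\circ$, and to be $*$ elsewhere. This map is smooth and invariant. The twist $M_f$ is assembled in the same way as $M$, except that $S^2\times F_i$ is replaced by $\psi_i^*E(F_i)$. The tube which is removed lies in the part $U\times F_i$ that these two manifolds have in common.

Removing tubes from two oriented manifolds and gluing the boundaries compatibly with the orientations gives a manifold cobordant to their disjoint union. Indeed, a cobordism is obtained by attaching $S^1\times D^{n-1}\times[0,1]$, along the two tubes, to one end of the cylinder on the disjoint union. Since $S^1\times Z$ bounds, \eqref{linear} shows that $[M_f]=\alpha$. By Lemma \ref{twist} and rescaling, $d(\alpha)\le\sqrt{1+\eps}\,\diam M$. As $\eps$ is arbitrary, \eqref{diamM} gives the upper bound in (i).

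{\em Part} (iii). Choose finitely many closed connected oriented $n$-manifolds whose classes generate $\Omega_n$, and include each with both orientations. Remove an open disk from each. Give what remains a metric of curvature at least $-1$ which near the boundary agrees with that of a Euclidean ball of some large radius $\rho$. The Pontryagin numbers map $\Omega_n$ to a lattice with finite kernel, so $\alpha$ is a sum of at most $C(n)(1+\|\alpha\|)$ of the generators. Apply Lemma \ref{network} with $m=n$, and substitute the corresponding pieces for Euclidean balls in $Z$. Since $Z$ bounds, this connected sum represents $\alpha$. It has curvature at least $-1-\eps$ and diameter at most $\diam Z^\circ+C(n)$. Rescaling gives (iii).

{\em The lower bound in} (i). By the Bishop-Gromov inequality, a closed connected $n$-manifold with curvature at least $-1$ and diameter $D$ is covered by $C(n)e^{(n-1)D}$ balls of radius $1$. Now apply Lemma \ref{betti}.

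{\em Part} (ii). Suppose that infinitely many classes of signature $s$ satisfy $d(\alpha)<D$. Represent them by pairwise noncobordant connected manifolds $M_i$ with curvature at least $-1$ and diameter less than $D$. For $n\ge5$ and $v>0$, closed $n$-manifolds with these bounds and volume at least $v$ fall into finitely many diffeomorphism types \cite{GPW}. Hence $\vol M_i\to0$.

By \cite[\S10]{BGP}, a subsequence converges in the Gromov-Hausdorff sense to an Alexandrov space with curvature at least $-1$, diameter at most $D$ and dimension at most $n-1$. The Bishop-Gromov inequality for Alexandrov spaces \cite[\S10]{BGP} shows that this space is covered by $C(n)e^{(n-2)D}$ balls of radius $1/2$. So some $M_i$ is covered by the same number of balls of radius $1$, and Lemma \ref{betti} gives
$$
1+|s|\le C'e^{(n-2)D},\qquad C'=C'(n).
$$
This fails for $D=(\log(1+|s|)-\log C'-1)/(n-2)$. For that value of $D$, therefore, only finitely many classes of signature $s$ satisfy $d(\alpha)<D$.
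\end{proof}

\begin{remark}
In the proof of the upper bound in (i), the coset representative $\beta$ cannot simply be added by a connected sum after twisting. A fixed Riemannian piece would bound the volume from below, and then only finitely many classes of a given signature could occur. This is why Lemma \ref{generators}(ii) is needed, even for torsion classes.
\end{remark}

The proof of (ii) is not effective. We do not know how large $\|\alpha\|$ must be, compared with $|\sigma(\alpha)|$, for the coefficient $1/(n-1)$ to give way to $1/(n-2)$.

\end{document}
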